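# Finite spectra for $\mathfrak{sl}(N)$ Khovanov–Rozansky homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mejía-Gómez recovered the integral $\mathfrak{sl}(N)$ Khovanov–Rozansky complex by applying a twisted cohomology theory to Kitchloo's spaces of broken symmetries. We remove the twist. For every $N$ and every oriented link $L$ we construct a finite spectrum $\mathcal X_N(L)$ with $U(N)$-action and prove that it is a link invariant, without localizing at any prime. It is built from a cube of finite spectra whose ordinary cohomology is Mejía-Gómez's complex. Over a field of characteristic zero, or of characteristic above an explicit bound, the cohomology of $\mathcal X_N(L)$ is Khovanov–Rozansky homology with its two gradings added. For odd $N\ge3$ the spectrum distinguishes links that have the same bigraded integral homology.

## 1. Introduction

### 1.1 The integral complex

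Fix $N\ge1$ and let $R=\mathbb Z[x_1,\dots,x_r]$, with $\deg x_a=2$. A word $w=i_1\cdots i_l$ in $\{1,\dots,r-1\}$ has a Bott–Samelson bimodule
$$B_w=R\otimes_{R^{s_{i_1}}}\cdots\otimes_{R^{s_{i_l}}}R .$$
Write $X_{d,a}$, $0\le d\le l$, for the variables in the $d$-th factor, and put $x_a=X_{0,a}$, $y_a=X_{l,a}$. The Hochschild homology $HH(B_w)$ is computed by the Koszul complex with $d\hat x_a=x_a-y_a$. Its top group is
$$I_w=\{b\in B_w:(x_a-y_a)b=0\text{ for all }a\}.$$

By [MG, Lemmas 1 and 2], $HH(B_w)$ is torsion-free and the classes
$$\kappa_n=\frac1{n+1}\sum_a\frac{x_a^{n+1}-y_a^{n+1}}{x_a-y_a}\,\hat x_a$$
are integral. (They are called $\beta_n$ there.) Moreover $K_w=H(HH(B_w),\kappa_N)$ is free abelian and lies in top Hochschild degree, so it is a quotient of $I_w$.

Put $A=H^*(BU(N))=\mathbb Z[t_1,\dots,t_N]^{S_N}$ and $\wp(x)=\prod_m(x-t_m)=\sum_n a_nx^n$. The equivariant version of $K_w$ is
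$$K^A_w=H\big(HH(B_w)\otimes A,\ \kappa_\wp\big),\qquad \kappa_\wp=\textstyle\sum_n a_n\kappa_n .$$
Filtering by powers of the augmentation ideal $A_+$ shows that it also lies in top Hochschild degree. Hence $K_w^A/A_+K^A_w=K_w$.

A *colouring* of $w$ is a ring map $B_w\to\mathbb Z[t_1,\dots,t_N]$ that sends each $X_{d,a}$ to some $t_m$, gives $x_a$ and $y_a$ the same value, and gives $X_{d-1,i_d}$ and $X_{d-1,i_d+1}$ different values for each $d$. By [KR, Ra], $K_w\otimes\mathbb Q$ is the Khovanov–Rozansky space of the closed graph of $w$. Its dimension is therefore the number of colourings [MOY].

Let $\beta$ be a braid word on $r$ strands with writhe $e$ and closure $L$. The groups $K_w$, for the subwords $w$ of $\beta$ with signs forgotten, form a cube. Its edges are induced by restriction and Gysin maps of Bott–Samelson varieties [MG, §1.2]. If $w$ keeps $l_+$ positive and $l_-$ negative letters, an element of $I_w$ of degree $d$ gets the bidegree
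$$(h,q)=\big(l_--l_+,\ d-2l_--(N-1)(r-e)\big).$$
Write $KR_N^{h,q}(L;\Lambda)$ for the homology of this complex with coefficients in $\Lambda$, and $KR_{U(N)}$ for the version made from $K^A_w$. For $\Lambda=\mathbb Z$, $KR_N$ is the invariant of [MG, Theorem 1]. For $\Lambda=\mathbb Q$ it is the homology of [KR], up to the mirror convention.

### 1.2 Previous results

* Kitchloo [K1, K2] constructed a filtered spectrum whose Borel cohomology spectral sequence has HOMFLY-PT homology on the second page. The cohomology of the total spectrum records only the number of components of $L$.
* Mejía-Gómez [MG] obtained $KR_N(L;\mathbb Z)$, and a universal version, from the same spaces by twisting the cohomology theory. The spaces do not depend on $N$.
* For $N=2$, Lipshitz and Sarkar [LS] constructed a spectrum for each quantum degree.
* For $N\ge3$, Jones, Lobb and Schütz [JLS] constructed spectra for matched diagrams. They left invariance open and asked for a construction for all links.
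* Hu, Kriz and Somberg [HKS] constructed an $\mathfrak{sl}(N)$ homotopy type under a large prime hypothesis.
* Manolescu [Ma] defined a singly graded symplectic $\mathfrak{sl}(N)$ homology. Its agreement with $KR_N$ is known for $N=2$ in characteristic zero [AS] and is conjectural in general; see [AHM].

### 1.3 New results

**Theorem A.** *For every $N\ge1$ and every braid $\beta$ with closure $L$, the construction of §4 gives a finite spectrum $\mathcal X_N(L)$ with $U(N)$-action. It has the following properties.*

1. *Up to equivalence of spectra with $U(N)$-action, it depends only on the oriented link $L$. The unknot gives $\Sigma^{1-N}\mathbb{CP}^{N-1}_+$.*
2. *A word of length $k$ for $\beta$ presents $\mathcal X_N(L)$, up to shift, as the total cofibre of a $k$-cube of finite spectra with even cells. The ordinary integral cohomology of this cube is the cube of the $K_w$. Its Borel cohomology is the cube of the $K_w^A$. In particular there is a spectral sequence*
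$$E_2^{h,q}=KR_N^{h,q}(L;\mathbb Z)\Longrightarrow H^{h+q}(\mathcal X_N(L);\mathbb Z).$$
3. *Let $\mathbb F$ be a field of characteristic $0$, or of characteristic $p$ with $2p-1>k$. Then*
$$H^n(\mathcal X_N(L);\mathbb F)\cong\bigoplus_{h+q=n}KR_N^{h,q}(L;\mathbb F).$$
*The same isomorphism of vector spaces holds for $H^*_{U(N)}$ and $KR_{U(N)}$.*
4. *For every odd $N\ge3$ there are two links with isomorphic bigraded groups $KR_N(-;\mathbb Z)$ whose spectra are inequivalent, even after forgetting the action.*

The proof also describes Mejía-Gómez's groups without potentials, denominators or a twisting differential.

**Theorem B.** *$K_w^A$ is a free $A$-module. It is isomorphic, compatibly with edge maps, to the image of evaluation at all colourings,*
$$\mathrm{ev}:I_w\otimes A\longrightarrow\prod_{\text{colourings}}\mathbb Z[t_1,\dots,t_N].$$

There are two limitations. The quantum grading contributes to the dimensions of cells, as in Kitchloo's work, so $\mathcal X_2$ is not the Lipshitz–Sarkar spectrum. Also, at primes with $2p-1\le k$ I obtain the spectral sequence but do not prove that it degenerates.

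**Method and credit.** Kitchloo's spaces map to $U(r)$, and their cohomology is the space of global sections of a sheaf on that group. We instead take Sato's microlocalization [KS] of the corresponding sheaf on $GL_r(\mathbb C)$ at the identity. We then pull it back to $(\mathbb{CP}^{N-1})^r$ along the Gram matrix.

Sheaves on $GL_r$ were used for HOMFLY-PT homology in [WW]. The trace argument in §3 comes from Lusztig's theory of character sheaves. The induction in §5 goes back to [Wu, Ra], and §6 is a weight argument in the style of Deligne. Iterated projective bundles and orthogonal lines appear in related roles in [CK, LZ].

## 2. Microlocalization

### Conventions

"Sheaf" means sheaf of spectra, and $\mathbb S$ is the constant sheaf of sphere spectra. We use the six operations on locally compact Hausdorff spaces [Vo], with proper and smooth base change and the projection formula. All spaces are finite-dimensional, so equivalences can be checked on stalks.

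Sheaves on a quotient stack by a Lie group are defined by descent, and the operations extend to representable maps by smooth base change. A sheaf on $\mathrm{pt}/U(N)$ is a spectrum with $U(N)$-action. This Borel notion is the one meant in Theorem A.

A virtual real vector bundle $\nu$ has an invertible Thom sheaf $S^\nu$. For a submersion $\pi$ we have $\pi^!=S^{T_\pi}\otimes\pi^*$. We often use homotopy invariance:

**(H)** If $\pi$ is a submersion with contractible fibres, then $\mathcal F\to\pi_*\pi^*\mathcal F$ is an equivalence.

For a closed set $Z$, $\Gamma_Z$ denotes sections with support in $Z$. The skyscraper sheaf at $0$ is $\delta_0$. Everything in §§2–4 holds with the same proofs for sheaves of complexes of abelian groups.

### The functor $\mu$

Let $E$ be a real vector space, and let $\mathcal F$ be a sheaf on a neighbourhood of $0\in E$. Put $Z=\{(x,\xi)\in E\times E^*:\langle\xi,x\rangle\ge0\}$ and
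$$\mu\mathcal F=(\Gamma_Z\,\mathrm{pr}_E^*\mathcal F)|_{\{0\}\times E^*}.$$
This functor is exact, depends only on the germ of $\mathcal F$, and respects linear group actions.

**Lemma 2.1.**

(a) *Let $U\ni0$ be open and let $\Omega\subset E^*$ be nonempty, open and convex. Put $\Omega^\circ=\{x:\langle\xi,x\rangle\ge0\text{ for all }\xi\in\Omega\}$. Then $\Gamma_Z(U\times\Omega,\mathrm{pr}^*\mathcal F)\simeq\Gamma_{\Omega^\circ}(U,\mathcal F)$.*

(b) *If $\psi$ is a germ of a diffeomorphism with $\psi(0)=0$ and $D\psi(0)=1$, then $\mu(\psi^*\mathcal F)\simeq\mu\mathcal F$ naturally. This is equivariant for any compact linear group commuting with $\psi$.*

(c) *For $i:\{0\}\to E$ there is a natural equivalence $i^!\mathcal F\simeq\Gamma(E^*,\mu\mathcal F)$.*

*Proof.* (a) The maps $U\times\Omega\to U$ and $(U\times\Omega)\setminus Z\to U\setminus\Omega^\circ$ are submersions with nonempty convex fibres. Apply (H).

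(b) Write $\psi(x)=J(x)x$, where $J(x)=\int_0^1D\psi(tx)\,dt$. Near $x=0$, the map $(x,\xi)\mapsto(\psi(x),\xi\circ J(x)^{-1})$ is an equivariant diffeomorphism. It preserves $Z$ and is the identity on $\{0\}\times E^*$.

(c) The sheaf $\mu(i_*i^!\mathcal F)$ is constant with value $i^!\mathcal F$, which gives the map. The sheaf $\mu\mathcal F$ is equivariant for scaling by $\mathbb R_{>0}$. Apply (H) to the action map $\mathbb R_{>0}\times\Omega\to E^*$, for balls $\Omega$ about $0$. This shows that the global sections equal the stalk at $0$. For such balls $\Omega^\circ=\{0\}$, so that stalk is $i^!\mathcal F$ by (a). ∎

For $E=E_1\oplus E_2$, the inclusion $Z_1\times Z_2\subset Z$ gives a natural equivariant map
$$\mu\mathcal G\boxtimes\mu\mathcal F\longrightarrow\mu(\mathcal G\boxtimes\mathcal F).\tag{1}$$

**Lemma 2.2.** *On $E_1$ we have $\mu\delta_0=\mathbb S$ and $\mu\mathbb S=S^{-E_1}\delta_0$. The functor $\mu$ takes the Gysin map $S^{-E_1}\delta_0\to\mathbb S$ to restriction to the origin. The map (1) is an equivalence for every $\mathcal F$, provided the underlying sheaf of $\mathcal G$ is built from $\delta_0$ and $\mathbb S$ by finitely many shifts and cones.*

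*Proof.* The assertions about $\delta_0$ follow from base change. Use coordinates $(z,x)$ on $E_1\oplus E_2$ and dual coordinates $(\eta,\xi)$. We prove two claims:

* $\mu(\mathbb S\boxtimes\mathcal F)$ vanishes where $\eta\ne0$.
* The map $\mu(S^{-E_1}\delta_0\boxtimes\mathcal F)\to\mu(\mathbb S\boxtimes\mathcal F)$ is an equivalence where $\eta=0$.

We compute stalks using products of balls $U=U_1\times U_2$ and $\Omega=\Omega_1\times\Omega_2$. We may take $U_2$ as small as we like in terms of the other three balls.

Suppose $0\notin\overline\Omega_1$. For $U_2$ small, the fibres of $(U\times\Omega)\setminus Z\to U_2\times\Omega$ are the nonempty convex sets $\{z\in U_1:\langle\eta,z\rangle<-\langle\xi,x\rangle\}$. The sheaf is pulled back from $U_2\times\Omega$, so (H) gives the first claim.

Now let $\Omega_1$ be the ball of radius $\epsilon$ about $0$. Then
$$\Omega^\circ=\{(z,x):\epsilon|z|\le\inf_{\xi\in\Omega_2}\langle\xi,x\rangle\}.$$
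Let $\pi:U\to U_2$ be the projection. For $U_2$ small, $\Omega^\circ\cap U$ is proper over $U_2$. Its fibres are closed balls over $\Omega_2^\circ$ and are empty elsewhere. Hence $\pi_!\mathbb S_{\Omega^\circ}\to\pi_!\mathbb S_{0\times\Omega_2^\circ}$ is an equivalence. Since $\pi^*\mathcal F=\pi^!(S^{-E_1}\otimes\mathcal F)$, adjunction gives
$$\Gamma_{0\times\Omega_2^\circ}(U,\pi^*\mathcal F)\simeq\Gamma_{\Omega^\circ}(U,\pi^*\mathcal F).$$
By Lemma 2.1(a), this is the second claim.

Taking $E_2=0$ gives the assertions about $\mu\mathbb S$ and the Gysin map. The two claims and the naturality of (1) then show that (1) is an equivalence for $\mathcal G=\mathbb S$. The general case follows by exactness. ∎

**Lemma 2.3.** *Let $E=\mathbb C$ with pairing $\operatorname{Re}(\eta z)$. Let $j$ denote the inclusion of the complement of $0$, in $E$ or in $E^*$. Equivariantly for rotations,*
$$\mu(j_!\mathbb S)\simeq j_*\mathbb S[-1],\qquad \mu(S^E\otimes j_*\mathbb S)\simeq j_!\mathbb S[1].$$

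*Proof.* The sheaf $j_*\mathbb S$ is the cofibre of the Gysin map, so the second formula follows from Lemma 2.2.

For the first, let $u$ be the inclusion of $Z^c=\{\operatorname{Re}\eta z<0\}$. The sheaf $\mathrm{pr}^*j_!\mathbb S$ vanishes on $\{z=0\}$ and is constant on $Z^c$. Thus $\mu(j_!\mathbb S)=(u_*\mathbb S)|_{z=0}[-1]$. The projection $Z^c\cap\{|z|<\epsilon\}\to\{\eta\ne0\}$ has half-discs as fibres. So (H) identifies $(u_*\mathbb S)|_{z=0}$ with $j_*\mathbb S$. ∎

## 3. A trace on the Hecke category

Let $G=GL_r(\mathbb C)$. Let $B$ be the upper triangular subgroup, $T$ the compact diagonal torus, and $P_i\supset B$ the minimal parabolic subgroups. Let $\mathfrak n\subset\mathfrak b\subset\mathfrak g$ be the strictly upper triangular, upper triangular and arbitrary matrices.

Let $W=\mathbb C^N$. All sheaves are understood to be $U(N)$-equivariant, with $U(N)$ acting only through $W$. Thus $\Gamma$ takes values in spectra with $U(N)$-action.

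### Braids

Let $\mathcal H_r$ be the category of sheaves on $B\backslash G/B$. This is the stack of $r$-dimensional vector spaces with two complete flags $F,F'$. Convolution is
$$\mathcal F*\mathcal G=\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*\mathcal F\otimes\mathrm{pr}_{23}^*\mathcal G).$$
Let $\delta$, $C_i$ and $\Delta_i$ be the constant sheaves on $B$, $P_i$ and $P_i\setminus B$, extended by zero. The unit for convolution is $\delta$.

Put $\lambda_a=F_a/F_{a-1}$. Then $\alpha_i=\operatorname{Hom}(\lambda_i,\lambda_{i+1})$ is the normal bundle of $B$ in $P_i$. For a virtual complex representation $\nu$ of $B\times U(N)$, put $\langle\nu\rangle=S^\nu\otimes\delta$. By (H), this object depends only on the underlying real representation of $T\times U(N)$. We have
$$\Delta_i=\operatorname{fib}(C_i\to\delta),\qquad\text{and we define}\qquad \Delta_i^{-1}=\operatorname{cofib}(\delta\to\langle\alpha_i\rangle*C_i).\tag{2}$$
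The maps are restriction and the Gysin map. Thus $\Delta_i^{-1}=\langle\alpha_i\rangle*\nabla_i$, where $\nabla_i$ is the direct image of the constant sheaf on $P_i\setminus B$.

**Lemma 3.1.** *The $\Delta_i$ satisfy the braid relations, $\Delta_i^{-1}$ is inverse to $\Delta_i$, and $\Delta_i*\langle\nu\rangle\simeq\langle s_i\nu\rangle*\Delta_i$.*

*Proof.* This is the usual argument, keeping track of Thom sheaves. For a reduced word of a permutation $u$, multiplication identifies the product over $B$ of the cells $Bs_iB$ with $BuB$. This gives the braid relations. On $P_i\setminus B$, the line bundles of $F'$ are those of $F$ permuted by $s_i$. This gives the last formula, and its analogue for $\nabla_i$.

The stalk of $\Delta_i*\nabla_i$ at a pair $F\ne F''$ in $P_i$ is the relative cochain spectrum of $(\mathbb C,\{0\})$, which is zero. On the diagonal we get the compactly supported cochains of an affine line with tangent space $\alpha_i^*$. So $\Delta_i*\nabla_i\simeq\langle-\alpha_i\rangle$. The same computation applies to $\nabla_i*\Delta_i$. ∎

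Each braid $\beta$ therefore has an object $\Delta_\beta$, well defined up to equivalence.

### The functor $\Phi$

Regard $\mathcal F\in\mathcal H_r$ as a sheaf on $G$, equivariant for conjugation by $B$. Use the coordinate $x=g-1\in\mathfrak g$ and the pairing $\operatorname{Re}\operatorname{tr}(Yx)$. Define a $B$-equivariant sheaf on $\mathfrak g$ by
$$m\mathcal F=S^{\mathfrak b}\otimes\mu\mathcal F .$$

**Lemma 3.2.** *The sheaf $m\mathcal F$ is supported on $\mathfrak n$. The sheaf $m(C_i*\mathcal F)$ is supported on $\{Y\in\mathfrak n:Y_{i,i+1}=0\}$.*

*Proof.* The two sheaves on $G$ are pulled back from $Q\backslash G$, with $Q=B$ and $Q=P_i$ respectively. Choose a complement $\mathfrak c$ to $\mathfrak q=\operatorname{Lie}Q$. In the coordinates $(x,x')\mapsto(1+x)(1+x')$ on $\mathfrak q\oplus\mathfrak c$, the sheaf has the form $\mathbb S\boxtimes\mathcal F'$. By Lemmas 2.1(b) and 2.2, its microlocalization is supported on $\mathfrak q^\perp$. ∎

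Let $v_1,\dots,v_r\in W^*$ be unit row vectors, forming an $r\times N$ matrix $v$. Let $\gamma(v)\in\mathfrak n$ be the strictly upper triangular part of the Gram matrix, so that
$$vv^*=1+\gamma(v)+\gamma(v)^* .$$
Put $\mathbb P=\mathbb P(W^*)\cong\mathbb{CP}^{N-1}$. Dividing by $T$ gives a map $\gamma:\mathbb P^{\times r}\to\mathfrak n/T$. The bundle $\lambda_a$ pulls back to $\mathcal O(1)$ on the $a$-th factor, and $v_a$ is a surjection $W\to\lambda_a$. Define
$$\Phi(\mathcal F)=\Gamma(\mathbb P^{\times r},\gamma^*m\mathcal F),\qquad \widetilde\Phi(\mathcal F)=\Gamma(\mathfrak n/T,m\mathcal F).$$
Let $\rho:\widetilde\Phi\to\Phi$ be pullback along $\gamma$.

To prove that $\Phi$ is a trace, we describe it using a $G$-invariant set. Put $\mathcal V=\mathfrak g\times\operatorname{Hom}(W,\mathbb C^r)$. Let $\mathcal U\subset\mathcal V$ be the open set where the block matrix $(Y\mid v)$ has rank $r$. It is invariant under $g(Y,v)=(gYg^{-1},gv)$. Let $\mathcal U_{\mathfrak n}$ be the part where $Y\in\mathfrak n$.

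**Lemma 3.3.** *The group $B$ acts freely on $\mathcal U_{\mathfrak n}$. The map $v\mapsto(\gamma(v),v)$ induces a $U(N)$-equivariant diffeomorphism $\mathbb P^{\times r}\cong\mathcal U_{\mathfrak n}/B$.*

*Proof.* Induct on $r$. Write $Y=\begin{pmatrix}0&y\\0&Y'\end{pmatrix}$ and $v=\begin{pmatrix}v_1\\v'\end{pmatrix}$. Then $(Y\mid v)$ has full rank exactly when $(Y'\mid v')$ has full rank and $(y\mid v_1)$ is outside its row space.

The kernel of the projection from $B$ to its lower right block acts by
$$(y\mid v_1)\mapsto a(y\mid v_1)+\phi\,(Y'\mid v'),$$
where $a\in\mathbb C^\times$ and $\phi$ is a row vector. So $\mathcal U_{\mathfrak n}/B$ is a projective bundle over the corresponding space for $r-1$. Its fibre is the projectivization of the $N$-dimensional quotient $\mathcal Q$ by that row space.

It remains to show that, when $Y'=\gamma(v')$, the linear map $W^*\to\mathcal Q$, $v_1\mapsto(v_1v'^*\mid v_1)$, is injective. Suppose $(v_1v'^*\mid v_1)=\phi(Y'\mid v')$. Then $\phi v'v'^*=\phi Y'$, so $\phi(1+Y'^*)=0$. Since $Y'^*$ is nilpotent, $\phi=0$, and hence $v_1=0$. ∎

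By Lemmas 3.2 and 3.3 and (H),
$$\Phi(\mathcal F)=\Gamma(\mathcal U/B,m\mathcal F),\qquad\widetilde\Phi(\mathcal F)=\Gamma(\mathcal V/B,m\mathcal F),\tag{3}$$
and $\rho$ is restriction from $\mathcal V$ to $\mathcal U$.

**Proposition 3.4 (trace).** *We have $\Phi(\mathcal F*\mathcal G)\simeq\Phi(\mathcal G*\mathcal F)$ whenever $\mathcal G$ is $\Delta_i^{\pm1}$ or $\langle\nu\rangle$. With integer coefficients, such equivalences exist for both $\Phi$ and $\widetilde\Phi$ and for all $\mathcal F,\mathcal G$. They are natural in both variables and compatible with $\rho$.*

*Proof.* Let $\operatorname{ch}\mathcal F$ be the direct image of $\mathcal F$ along $G/_{\rm ad}B\to G/_{\rm ad}G$. This map is proper, with fibre $G/B$. Direct image commutes with $\Gamma_Z$, and proper direct image commutes with pullback. Therefore
$$\Gamma(\mathcal U/B,\mu\mathcal F)\simeq\Gamma(\mathcal U/G,\mu\operatorname{ch}\mathcal F),$$
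and compatibly so for $\mathcal V$.

By proper base change, $\operatorname{ch}(\mathcal F*\mathcal G)$ is the direct image of $\mathcal F(F,F')\otimes\mathcal G(F',gF)$ from the stack of triples $(g,F,F')$. The automorphism $(g,F,F')\mapsto(g,F',gF)$, together with the isomorphism $g:(F,F')\cong(gF,gF')$, identifies it naturally with $\operatorname{ch}(\mathcal G*\mathcal F)$.

This proves all the assertions with $\mu$ in place of $m$. With integer coefficients, $S^{\mathfrak b}$ is just a shift. In general $m\mathcal F=\mu(\langle\mathfrak b\rangle*\mathcal F)$. The object $\langle\mathfrak b\rangle$ commutes with $\langle\nu\rangle$. It commutes with $\Delta_i^{\pm1}$ by Lemma 3.1, because $s_i\mathfrak b\cong\mathfrak b$ as real representations of $T$. ∎

### Removing a strand

Let $P'\subset G$ be the stabilizer of the first coordinate line. Define $\iota:\mathcal H_{r-1}\to\mathcal H_r$ by pulling back along $P'\to GL_{r-1}$ and extending by zero. This functor preserves convolution. It raises the indices of $C_i$, $\Delta_i^{\pm1}$ and $\lambda_a$ by one. For $Y\in\mathfrak n$, let $Y'$ again denote the lower right block.

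**Proposition 3.5.** *Let $\mathcal G$ be built by finitely many shifts and cones from Thom twists of $\delta$ and $C_1$. Let $\mathcal G_0$ be its restriction to the line $\{1+ze_{21}\}$. For $\mathcal F\in\mathcal H_{r-1}$ there is a natural equivalence on $\mathfrak n/T$,*
$$m(\mathcal G*\iota\mathcal F)\simeq Y_{12}^*(\mu\mathcal G_0)\otimes (Y')^*(m\mathcal F).$$
*The first factor takes these values:*

| $\mathcal G$ | $\delta$ | $C_1$ | $\Delta_1$ | $\Delta_1^{-1}$ |
|---|---|---|---|---|
| $\mu\mathcal G_0$ | $\mathbb S$ | $S^{-\alpha_1}\delta_0$ | $j_*\mathbb S[-1]$ | $j_!\mathbb S[1]$ |

*Proof.* Near the identity write
$$g=\begin{pmatrix}1&0\\u&1\end{pmatrix}\begin{pmatrix}a&b\\0&g'\end{pmatrix},\qquad u=(z,u'')\in\mathbb C\oplus\mathbb C^{r-2}.$$
These coordinates are $T$-equivariant and agree with the matrix entries to first order.

Since $P_1\cap P'=B$, multiplication embeds $P_1\times^BP'$ in $G$ as a closed subset. Near the identity this subset is $\{u''=0\}$. Hence, in these coordinates,
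$$\mathcal G*\iota\mathcal F=\mathcal G_0(z)\boxtimes\delta_0(u'')\boxtimes\mathbb S(a,b)\boxtimes\mathcal F(g').$$

Apply Lemmas 2.1(b) and 2.2. The variable dual to $z$ is $Y_{12}$. The second factor becomes constant in $Y_{13},\dots,Y_{1r}$. The third forces the first column of $Y$ to vanish. Its Thom twist cancels the first row of $\mathfrak b$ in $S^{\mathfrak b}$. This gives the formula. The table follows from Lemmas 2.2 and 2.3. ∎

## 4. The link invariant

Put $\tau_a=\operatorname{Hom}(W,\lambda_a)-\mathbb C^N$, where $\mathbb C^N$ has the trivial action. The tangent bundle of the $a$-th factor $\mathbb P$ is stably $\tau_a+\mathbb C^{N-1}$.

**Proposition 4.1.** *For $r\ge2$ and $\mathcal F\in\mathcal H_{r-1}$,*
$$\Phi(\Delta_1*\iota\mathcal F)\simeq\Phi(\mathcal F)[-1],\qquad \Phi(\Delta_1^{-1}*\iota\mathcal F)\simeq\Phi(\mathcal F*\langle-\tau_1\rangle)[3-2N].$$

*Proof.* Let $\pi:\mathbb P^{\times r}\to\mathbb P^{\times(r-1)}$ forget the first factor. The section $\gamma^*Y_{12}=v_1v_2^*$ is transverse to zero. So $j_*\mathbb S$ and $j_!\mathbb S$ pull back to the corresponding extensions from the open set $O=\{v_1\not\perp v_2\}$.

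The map $\pi|_O$ is a vector bundle with fibre $T_{[v_2]}\mathbb P$. The direct images under $\pi$ of the two extensions are therefore $\mathbb S$ and $S^{-T\mathbb P}$. Now apply Proposition 3.5 and the projection formula. Proposition 3.4 moves the resulting twist to the right of $\mathcal F$. ∎

Let $\beta$ have $r$ strands and writhe $e$. For a component $c$ of its closure, let $r_c$ be its number of strands and $e_c$ the signed number of its self-crossings. These strands are permuted by an $r_c$-cycle, so
$$n_c=(r_c-e_c-1)/2$$
is an integer. Choose a strand $a(c)$ of each component and put $\nu_\beta=\sum_cn_c\tau_{a(c)}$.

**Definition.** Put
$$\Psi(\beta)=\Phi(\Delta_\beta*\langle\nu_\beta\rangle)\,[\,e+(N-1)(r-e)\,].$$
Let $\mathcal X_N(L)$ be the Spanier–Whitehead dual of $\Psi(\beta)$. Finiteness is proved in §5.

*Proof of Theorem A(1).* By Lemma 3.1 and Proposition 3.4, a twist $\langle\pm\tau_a\rangle$ can be moved through $\Delta_\beta$ and then around the trace. This replaces $a$ by an adjacent index in its cycle. So $\Psi(\beta)$ does not depend on the choices $a(c)$. The same two results give invariance under conjugation by each $\sigma_i$.

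By Markov's theorem it remains to compare $\beta$ with $\sigma_1^{\pm1}\iota(\beta)$. Choose all $a(c)$ among the old strands.

* A positive stabilization leaves every $n_c$ unchanged and raises the shift by $1$.
* A negative stabilization raises $n_c$ by $1$ on the affected component and raises the shift by $2N-3$.

In both cases the change cancels the one in Proposition 4.1.

For the trivial braid on one strand, $\Psi=\Gamma(\mathbb P,\mathbb S)[N-1]$. Its dual is $\Sigma^{1-N}\mathbb P_+$. ∎

## 5. Cohomology of the vertices

Until the last subsection of §5, sheaves have integer coefficients. For $w=i_1\cdots i_l$ put $C_w=C_{i_1}*\cdots*C_{i_l}$. Let $M_w$ and $\widetilde M_w$ be the $U(N)$-equivariant cohomology of $\Phi(C_w)$ and $\widetilde\Phi(C_w)$. Let $\overline M_w$ be the nonequivariant cohomology of $\Phi(C_w)$.

On $G/B$, the sheaf $C_w$ is $\pi_*\mathbb Z$, where $\pi:BS_w\to G/B$ is the Bott–Samelson map. So the ring $H_T^*(BS_w)=B_w$ acts on $C_w$. Here $X_{d,a}$ is $c_1(\lambda_a)$ for the $d$-th flag. The map $\rho$ is $B_w$-linear.

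**Lemma 5.1.** *We have $\widetilde M_w\cong I_w\otimes A$, compatibly with the $B_w$-action and with edge maps.*

*Proof.* Let $o\in G/B$ be the base point and $D=\pi^{-1}(o)$. The submersion $G\to G/B$ has vertical tangent space $\mathfrak b$ at $1$. So Lemma 2.1(c) naturally identifies $\widetilde\Phi(C_w)$ with the $T$-equivariant sections of the costalk of $\pi_*\mathbb Z$ at $o$. Hence
$$\widetilde M_w=H_T^*(BS_w,BS_w\setminus D)\otimes A .$$

The $T$-fixed points of $BS_w$ are isolated. Take the Białynicki-Birula paving [BB] for a generic cocharacter whose cells on $G/B$ are the Schubert cells. The map $\pi$ sends cells into cells, and $\{o\}$ is a cell. So both $D$ and its complement have $T$-stable affine pavings. Borel–Moore homology and Poincaré duality give an exact sequence of free $R$-modules
$$0\to H_T^*(BS_w,BS_w\setminus D)\to B_w\to H_T^*(BS_w\setminus D)\to0 .$$

By the localization theorem, the last two modules embed in the cohomology of their fixed points. So the first consists of the classes that vanish at all fixed points outside $D$. At a fixed point over a permutation $u$, the class $y_a$ restricts to $x_{u(a)}$. Thus $I_w$ has the same description. ∎

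**Lemma 5.2.** *The map $\rho:I_w\otimes A\to M_w$ is onto. The $A$-module $M_w$ is free, of rank the number $n(w)$ of colourings. Likewise $I_w\to\overline M_w$ is onto, and $\overline M_w$ is free abelian of rank $n(w)$.*

*Proof.* We treat $M_w$; the proof for $\overline M_w$ is identical.

Let $b_i=1-s_i$ act on $(\mathbb Z^N)^{\otimes r}$. Multiply each standard basis vector by $(-1)^{\text{number of inversions}}$. In the new basis, $b_i$ kills a vector whose entries $i$ and $i+1$ agree. It sends any other basis vector to itself plus its transposed vector. Therefore
$$n(w)=\operatorname{tr}(b_{i_1}\cdots b_{i_l}).$$

Distant $C_i$ commute. The projective bundle formula and the blow-up formula give
$$C_i*C_i\cong C_i\oplus C_i[-2],\qquad C_i*C_j*C_i\cong\mathbb Z_{P_{ij}}\oplus C_i[-2]\quad(|i-j|=1).\tag{4}$$
Here $P_{ij}$ is generated by $P_i$ and $P_j$, and $BS_{iji}$ is the blow-up of $P_{ij}/B$ along $P_i/B$. Correspondingly, $b_i^2=2b_i$ and $b_ib_jb_i+b_j=b_jb_ib_j+b_i$.

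Induct on $r$, and then on the length of $w$. For $r=1$, the map $\rho$ is $A[x_1]\to A[x_1]/\wp(x_1)$.

Surjectivity passes to direct summands. So does freeness, since finitely generated graded projective $A$-modules are free. Given the lemma for shorter words, (4) shows that its truth for $w$ is unchanged by braid moves. It also shows that the lemma holds if $w$ has two equal adjacent letters. By Proposition 3.4, its truth is unchanged by cyclic rotation.

Braid moves turn a non-reduced word into one with two equal adjacent letters. They turn a reduced word into one that contains the letter $1$ at most once. We may therefore assume that $C_w$ is $\iota C_{w'}$ or $C_1*\iota C_{w'}$.

Apply Proposition 3.5.

* In the first case, $\gamma^*mC_w$ is the pullback of $\gamma^*mC_{w'}$ to a $\mathbb{CP}^{N-1}$-bundle.
* In the second case it is, up to shift, the pullback to the $\mathbb{CP}^{N-2}$-bundle $\{v_1\perp v_2\}$.

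The projective bundle formula gives $M_w=\bigoplus_a x_1^aM_{w'}$, up to shift, with $N$ and $N-1$ summands respectively. These numbers are the partial traces of $1$ and $b_1$, so the rank is $n(w)$.

The equivalence in Proposition 3.5 holds already on $\mathfrak n/T$. Hence classes pulled back from $M_{w'}$ lie in the image of $\rho$. Since $\rho$ is $x_1$-linear, it is onto. ∎

**Lemma 5.3.** *The kernel of $\rho:I_w\otimes A\to M_w$ equals the kernel of $\mathrm{ev}$.*

*Proof.* Put $\wp[x,x']=(\wp(x)-\wp(x'))/(x-x')$. We first show that the following elements act by zero on $M_w$:
$$x_a-y_a,\qquad\wp(X_{d,a}),\qquad\wp[X_{d-1,i_d},X_{d-1,i_d+1}].\tag{5}$$
The first family kills $I_w$, and so kills $M_w$.

For the others, cut the word at the relevant flag and rotate it. The equivalence of Proposition 3.4 is natural in both factors, so it turns the variables at the cut into the variables $x_a$. On $\mathbb P^{\times r}$ we have $\wp(x_a)=0$. If the rotated word begins with $i$, Lemma 3.2 shows that the sheaf is supported on $\{v_i\perp v_{i+1}\}$. There $W\to\lambda_i\oplus\lambda_{i+1}$ is onto. So $(x-x_i)(x-x_{i+1})$ divides $\wp(x)$, and $\wp[x_i,x_{i+1}]=0$.

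Let $\Bbbk=\mathbb Q(t_1,\dots,t_N)$, and let $\overline B$ be the quotient of $B_w\otimes\Bbbk$ by the elements (5). Since $\wp$ has distinct roots, $\overline B$ is a product of copies of $\Bbbk$. For roots $t,t'$, we have $\wp[t,t']=0$ exactly when $t\ne t'$. So the factors of $\overline B$ are indexed by the colourings.

Localize $B_w\otimes\Bbbk$ at a colouring. At a letter with incoming variables $X,X'$, an outgoing variable $X''$ satisfies $(X''-X)(X''-X')=0$. Exactly one of these factors is a unit. So in the local ring the letter either preserves its two variables or exchanges them.

It follows that $y_a=x_{u(a)}$ in the local ring, for some permutation $u$. This permutation preserves each colour class. It also preserves the order within each class, since strands of equal colour are never exchanged. Hence $u=1$, and $I_w$ localizes to the unit ideal.

Evaluation therefore induces an isomorphism $I_w\otimes_{B_w}\overline B\cong\overline B$. The space $M_w\otimes_A\Bbbk$ is a quotient of $I_w\otimes_{B_w}\overline B$. By Lemma 5.2 both have dimension $n(w)$, so they are equal. Finally, $M_w$ is free, so it embeds in $M_w\otimes_A\Bbbk$. ∎

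*Proof of Theorem B.* In the rational Koszul representative of $\kappa_\wp$, the coefficient of $\hat x_a$ becomes $\wp(x_a)$ on setting $y_a=x_a$. It therefore vanishes at every colouring. So $\mathrm{ev}$ kills $\kappa_\wp\cdot(HH_{r-1}(B_w)\otimes A)$. Lemmas 5.2 and 5.3 now give a surjection $K_w^A\to M_w$.

Modulo $A_+$, this is a surjection between free abelian groups of rank $n(w)$, by §1.1 and Lemma 5.2. So it is an isomorphism modulo $A_+$. Since $M_w$ is free, the kernel is a direct summand, and it vanishes by the graded Nakayama lemma. Thus
$$K_w^A\cong M_w\cong\operatorname{im}(\mathrm{ev}).$$
Similarly $M_w/A_+M_w\to\overline M_w$ is a surjection between free groups of equal rank. Hence $K_w\cong\overline M_w$.

All these isomorphisms are induced by the identity of $I_w$, so they commute with edge maps. ∎

### Proof of Theorem A(2)

We return to sheaves of spectra. On a manifold of dimension $d$, sections over an open set lower connectivity by at most $d$ [Lu, Theorem 7.2.3.6]. So the underlying nonequivariant functor of $\Phi$ lowers connectivity by a bounded amount. It is exact, and so commutes with tensoring by finite spectra. The spectra $H\mathbb Z$ and $H\mathbb F_p$ have finite skeleta. It follows that
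$$\Phi(\mathcal F)\otimes H\Lambda\longrightarrow\Phi(\mathcal F\otimes H\Lambda),\qquad\Lambda=\mathbb Z,\ \mathbb F_p,\tag{6}$$
is an equivalence whenever $\mathcal F$ is bounded below.

Convolve the $k$ arrows in (2) that belong to the letters of $\beta$. This presents $\Psi(\beta)$ as a shift of the total fibre of a $k$-cube. Each vertex is $\Phi$ of a convolution of objects $C_i$ and $\langle\nu\rangle$, and is bounded below.

After tensoring with $H\mathbb Z$, each Thom twist becomes an even shift. By (6) and Lemma 5.2, each vertex has finitely generated free homology in even degrees. It is therefore a finite spectrum with even cells. So $\Psi(\beta)$ and its dual are finite.

The isomorphisms $\overline M_w\cong K_w$ and $M_w\cong K_w^A$ identify the cohomology of the dual cube with the two cubes of §1.1. The shift $[e]$ turns the factors (2) into
$$C_i\to\delta\ \text{ in degrees }-1,0,\qquad\qquad\delta\to C_i[2]\ \text{ in degrees }0,1 .$$
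Together with the shift $[(N-1)(r-e)]$, this gives the stated bigrading. Filtering the cube gives the spectral sequence. Since the vertex groups are free, we also get it with coefficients in any field. ∎

## 6. Degeneration

*Proof of Theorem A(3).* First take coefficients $\mathbb F_p$. By (6) we may work with constructible complexes of $\mathbb F_p$-vector spaces. We use two standard facts about a regular function $f$ and an algebraically constructible complex $\mathcal K$.

* There is a natural equivalence
$$(\Gamma_{\{\operatorname{Re}f\ge0\}}\mathcal K)|_{f=0}\simeq\operatorname{fib}(\mathcal K|_{f=0}\to\psi_f\mathcal K),$$
where $\psi_f$ denotes nearby cycles. See [KS, Exercise VIII.13] and [Sc, §1.3].
* With finite coefficients, nearby cycles and the six operations agree with their étale versions. If the data are defined over $\mathbb Q$, the absolute Galois group $\Pi$ of $\mathbb Q((t))$ acts naturally on the cohomology of the fibre above. See [SGA7, Exposés XIII and XIV].

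Apply these facts to $f(g,Y)=\operatorname{tr}Y(g-1)$, using the algebraic description (3) of $\Phi$, $\widetilde\Phi$ and $\rho$. Replace $T$ and $U(N)$ by their complexifications. In any given range of degrees, quotient stacks can be replaced by the usual finite-dimensional approximations over $\mathbb Q$, because nearby cycles commute with smooth pullback. The Thom sheaf of a complex bundle of rank $d$ becomes $\mathbb F_p(d)[2d]$.

The varieties, the function $f$ and the arrows (2) are all defined over $\mathbb Q$. So $\Pi$ acts on the spectral sequence of the cube.

Let $\chi:\Pi\to\mathbb F_p^\times$ be the cyclotomic character, which is surjective. The ring $B_w\otimes A\otimes\mathbb F_p$ is generated by Chern classes. So $\Pi$ acts on its part of degree $2d$ by $\chi^{-d}$.

The exact sequence in Lemma 5.1 consists of free groups and stays exact modulo $p$. Thus $\widetilde M_w\otimes\mathbb F_p$ embeds in that ring. This embedding is $\Pi$-equivariant, because it is built from counit maps $i_*i^!\to\mathrm{id}$ and smooth pullback. By Lemma 5.2, $M_w\otimes\mathbb F_p$ and $\overline M_w\otimes\mathbb F_p$ are $\Pi$-equivariant quotients of $\widetilde M_w\otimes\mathbb F_p$. The twist $(1)[2]$ at a negative letter preserves the relation between degree and character.

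So, before the overall normalizing shift, $E_1$ lies in even internal degrees, and $\Pi$ acts in internal degree $2d$ by $\chi^{-d}$. The same holds on every later page.

The differential $d_s$ lowers internal degree by $s-1$ and commutes with $\Pi$. It therefore vanishes unless $2(p-1)$ divides $s-1$. The first possible differential after $d_1$ is $d_{2p-1}$. A $k$-cube has $d_s=0$ for $s>k$. So both the ordinary and the equivariant spectral sequence degenerate at $E_2$ when $2p-1>k$.

For characteristic zero, fix the total degree $n$. The integral groups on both sides are finitely generated in each degree. So, for all large $p$, their dimensions in degree $n$ over $\mathbb Q$ and over $\mathbb F_p$ agree. This gives the result over $\mathbb Q$. Extension of scalars gives the other fields. ∎

## 7. Hopf links

The computation in Lemma 3.1 also gives $\Delta_1*C_1\simeq\langle-\alpha_1\rangle*C_1$. So $\mathcal G=\Delta_1*\Delta_1$ is the fibre of a map $\langle-\alpha_1\rangle*C_1\to\Delta_1$. By the table in Proposition 3.5, $\mu\mathcal G_0$ is the fibre of a map $S^{-2\alpha_1}\delta_0\to j_*\mathbb S[-1]$. This map is null by adjunction, since $j^*\delta_0=0$. Hence
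$$\mu\mathcal G_0\simeq S^{-2\alpha_1}\delta_0\ \oplus\ j_*\mathbb S[-2].\tag{7}$$

Let $\mathrm{Fl}=\{v_1\perp v_2\}\subset\mathbb P\times\mathbb P$. For the Hopf link, the closure of $\sigma_1^2$, formula (7) gives
$$\mathcal X_N(\mathrm{Hopf})\simeq\mathbb P_+\ \vee\ \Sigma^{-2}\,\mathrm{Fl}^{\,2\alpha_1},$$
where the superscript denotes a Thom spectrum. Compare the homology computation in [Wa].

*Proof of Theorem A(4).* Let $L_1$ and $L_2$ be the closures of the four-strand braids $\sigma_1^2\sigma_3^2$ and $\sigma_1^2\sigma_2^2$. Thus $L_1$ is a split union of two Hopf links. The link $L_2$ is a split union of a three-component chain and an unknot.

*The homologies agree.* The complex of bimodules for $\sigma_1^2$ has the standard reduced form
$$B_1\{2\}\xrightarrow{\,x_1-y_1\,}B_1\longrightarrow R .$$
Tensor it with the complex of a braid $\iota(\beta')$ and pass to the groups $K_w$. The first map becomes zero. By Proposition 3.5 and the proof of Lemma 5.2, the second becomes, up to sign, the Gysin map
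$$x_1-x_2:\ \bigoplus_{a=0}^{N-2}x_1^aK_{w'}\longrightarrow\bigoplus_{a=0}^{N-1}x_1^aK_{w'} .$$
This is split injective with cokernel $K_{w'}$, naturally in $w'$.

So the complex of $\sigma_1^2\iota(\beta')$ is homotopy equivalent to that of $\beta'$ tensored with a fixed bigraded free group $V$. Adding a split strand tensors it with another fixed free group $V_0$, the homology of the unknot. Both links therefore have homology $V^{\otimes2}\otimes V_0^{\otimes2}$.

*The spectra differ.* Both braids have $\nu_\beta=0$ and the same normalizing shift, which we ignore. Apply Proposition 3.5 repeatedly, using (7) for each squared generator. Each spectrum splits into four wedge summands, with top cells in dimensions
$$4N,\qquad 6N-2,\qquad 6N-2,\qquad 8N-4 .$$
The last summand is the Thom spectrum of a bundle $2\alpha\oplus2\alpha'$, where $\alpha$ and $\alpha'$ are complex line bundles. Its base is the closed oriented manifold
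$$Q_1=\mathrm{Fl}\times\mathrm{Fl}\quad\text{for }L_1,\qquad Q_2=\{v_1\perp v_2,\ v_2\perp v_3\}\times\mathbb P\quad\text{for }L_2 .$$
The bundle has $w_1=w_2=0$. By Wu's formula, the operation $Sq^2$ into the top degree of $H^*(\mathcal X_N(L_i);\mathbb F_2)$ is nonzero exactly when $w_2(Q_i)\ne0$.

We have $w_2(\mathbb P)=Nx$. The submanifold $\mathrm{Fl}\subset\mathbb P\times\mathbb P$ has normal bundle $\alpha_1^*$, so $w_2(\mathrm{Fl})=(N+1)(x_1+x_2)$. For odd $N\ge3$ this gives $w_2(Q_1)=0$ and $w_2(Q_2)\ne0$. So $Sq^2$ distinguishes the two spectra. ∎
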